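\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ve}{\varepsilon}
\allowdisplaybreaks
\begin{document}
\title{\textbf{The Sharp Hardy--Littlewood--Sobolev Inequality on Groups of Heisenberg Type}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} The best constant and all extremals of the diagonal Hardy--Littlewood--Sobolev inequality are determined, for every exponent $0<\lambda<Q$, on all but finitely many groups of Heisenberg type.
\medskip

\noindent\textbf{Keywords:} H-type group, Siegel half space, Hardy--Littlewood--Sobolev inequality, best constant
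\medskip

\noindent\textbf{AMS (2020) Subject Classification:} 43A80, 26D15, 46E35, 35R03

\section{Introduction and main results}
The Heisenberg group $\mathbb C^n\times\R$ carries the norm $|(z,t)|=(|z|^4+|t|^2)^{1/4}$ and has homogeneous dimension $Q=2n+2$. For $0<\lambda<Q$ and $p=2Q/(2Q-\lambda)$, its Hardy--Littlewood--Sobolev inequality reads
\begin{equation}\label{hls}
\Big|\iint\frac{\overline{f(x)}g(y)}{|y^{-1}x|^\lambda}\,dxdy\Big|\le C_\lambda\|f\|_p\|g\|_p .
\end{equation}
Frank and Lieb \cite{FL} found the best constant and showed that, up to symmetries, the only extremal is $((1+|z|^2)^2+|t|^2)^{-(2Q-\lambda)/4}$.

They also raised the problem of extending this theorem to Kaplan's groups of Heisenberg type \cite{K}, in which $t$ is a vector; it is recorded as a conjecture in \cite{CLZ1,WY}. Christ, Liu and Zhang treated the quaternionic Heisenberg groups for $\lambda\ge4$ and the octonionic one for $\lambda\ge12$ (\cite{CLZ1,CLZ2}). On a general H-type group, the best constant was found by Q.~Yang \cite{Y} for $\lambda=Q-2$ and by Wang and Yang \cite{WY} for $Q-2<\lambda<Q$, and Z.~Yang \cite{ZY} classified the extremals for $\lambda=Q-2$. We know of no result with $\lambda<Q-2$ on a group which is not of Iwasawa type. Three obstacles appear there. Such a group has no conformal inversion, so spherical harmonics do not diagonalize the kernel. The dual operator has order greater than two, so the ground state representation of \cite{WY} is lost. Finally, for small $\lambda$ the kernel is not positive definite. In this paper we solve the problem for all $\lambda$, on all H-type groups with finitely many possible exceptions.

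As Wang, Li and Liao \cite{WLL} do for the quaternionic Cauchy--Szeg\"o kernel, we write the kernel as a function of a single variable $\nu$ and apply Parseval's theorem and polar coordinates in the center. They fix their undetermined coefficients by testing on derivatives of $|1+q|^{-2}$. One of our steps resembles this: the undetermined coefficients are the weights in a sum of squares, and we fix them by testing on a power of $|1+q|$ and its derivatives.

Let $J_1,\dots,J_m$ be anticommuting, skew-symmetric, orthogonal $2n\times2n$ matrices. The associated H-type group is $\G=\R^{2n}\times\R^m$ with the law
$$(z,t)(z',t')=\big(z+z',\ t+t'+2(J_jz\cdot z')_{j=1}^m\big).$$
It carries the dilations $(z,t)\mapsto(Rz,R^2t)$, Lebesgue measure and the norm written above, and $Q=2n+2m$. Put $e_0=I$ and $e_j=J_j$. We identify $\nu\in\R^{m+1}$ with the matrix $\sum\nu_ie_i$, whose transpose is denoted by $\bar\nu$. For $x=(z,t)$ and $y=(z',t')$ let
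$$q=|z|^2+\sum_{j=1}^mt_je_j,\qquad [z,z']=\sum_{i=0}^m(z\cdot e_iz')e_i,\qquad \nu(x,y)=q+\bar q'-2[z,z'].$$
Then $|y^{-1}x|^2=|\nu(x,y)|$. Finally, set
$$W=|1+q|^2,\qquad V=\int_\G W^{-Q/2}dx=\pi^{n+m/2}\,\frac{\Gamma(n+m/2)}{\Gamma(2n+m)}.$$

\begin{theo}\label{t1}
There is an absolute constant $n_0$ such that, on every H-type group with $n\ge n_0$ and for every $0<\lambda<Q$:
\begin{enumerate}[(i)]
\item The inequality \eqref{hls} holds with
$$C_\lambda=2^{\lambda/2}V^{\lambda/Q}\,\frac{\Gamma(\frac{Q-\lambda}2)\,\Gamma(n+\frac{m+1}2)}{\Gamma(\frac{2Q-\lambda}4)\,\Gamma(n+\frac{m+1}2-\frac\lambda4)}.$$
\item Nonzero $f,g$ give equality if and only if, after a common left translation and dilation, both are constant multiples of $W^{-(2Q-\lambda)/4}$.
\end{enumerate}
\end{theo}

Up to isomorphism, only finitely many H-type groups have $n<n_0$. The case $m=1$ is \cite[Theorem 2.1]{FL}, so we assume $m\ge2$ from now on. Away from small $\lambda$ we prove more.

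\begin{theo}\label{t2}
Let $6m+14\le\lambda<Q$. Then (i) and (ii) hold whenever $\lambda\le Q-6m-54$, and also whenever $n\ge C_0m$, where $C_0$ is an absolute constant.
\end{theo}

Section 2 collects what we need about the Cayley transform and the Fourier transform in the center. Theorem \ref{t2} is proved in Section 3. The last section treats small exponents and completes the proof of Theorem \ref{t1}.

\section{Preliminaries}
We write $Kf(x)=\int|\nu(x,y)|^{-2\alpha}f(y)dy$ and
$$\alpha=\frac\lambda4,\quad\rho=\frac Q2,\quad\gamma=\rho-\alpha,\quad s=\rho-2\alpha,\quad\delta=\frac{m-1}2,\quad\beta=\alpha-\delta,\quad\theta=p-1=\frac\alpha\gamma .$$
Note that $s=n+1-2\beta$.

For $h>0$ and $y\in\G$ let $W_{h,y}(x)=|h+\nu(x,y)|^2/h$. Translations and dilations permute the probability measures $V^{-1}W_{h,y}^{-\rho}dx$ transitively. They also act isometrically on $L^p$ and preserve \eqref{hls}, so any $(h,y)$ can be moved to $(1,0)$. The Cayley transform is
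$$\zeta=(\zeta',\zeta'')=\Big(\frac{2(1+\bar q)z}W,\ \frac{2(1+\bar q)}W-1\Big)\in S^{2n+m}.$$
Its components are nonzero multiples of the first derivatives of $\log W_{h,y}$ at $(h,y)=(1,0)$.

Under $d\sigma=V^{-1}W^{-\rho}dx$, the vector $\hat z=z/|z|$ is uniform and independent of $q$. The M\"obius map $q\mapsto\zeta''$ gives $\zeta''$ a density proportional to $(1-|\zeta''|^2)^{n-1}$. Hence $\zeta$ is uniform on the sphere, and for $a<\rho/2$,
\begin{equation}\label{H}
H(a):=\int|1-\zeta''|^{-2a}d\sigma={}_2F_1(a,a-\delta;\rho-\delta;1)=\frac{\Gamma(\rho-2a)\Gamma(\rho-\delta)}{\Gamma(\rho-a)\Gamma(\rho-\delta-a)}.
\end{equation}
Thus $C_\lambda=4^\alpha V^{2\alpha/\rho}H(\alpha)$. We shall use the following form of Hersch's lemma, which is also in \cite[Section 2]{ZY}.

\begin{lem}\label{center}
Every absolutely continuous probability measure $\mu$ on $\G$ satisfies $\int\zeta\,d\mu=0$ after a translation and a dilation.
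\end{lem}
\begin{proof}
With $T=(1+h+|y|^2)^2/h$ we have $(CT)^{-1}\le W_{h,y}/W\le CT$. If $T\to\infty$, then along a subsequence $W_{h,y}(x)/W(x)\ge T/C_x$ for all $x$ with at most one exception. By Fatou's lemma, $\int\log(W_{h,y}/W)d\mu\to\infty$. So this integral has a minimum point, which we move to $(1,0)$.
\end{proof}

Let $\hat f(z,\tau)=\int f(z,t)e^{-i\tau\cdot t}dt$, and write $\tau=r\omega$ with $|\omega|=1$. Put $J_\tau=\sum\tau_jJ_j$. Split $z=z_++z_-$ and $\nabla_z=\partial_++\partial_-$ along the $\pm1$ eigenspaces of $iJ_\omega$ in $\mathbb C^{2n}$, and set
$$a=\frac{2rz_++\partial_+}{2\sqrt r},\quad a^\dagger=\frac{2rz_--\partial_-}{2\sqrt r},\quad b=\frac{2rz_-+\partial_-}{2\sqrt r},\quad b^\dagger=\frac{2rz_+-\partial_+}{2\sqrt r}.$$
These are two commuting systems of $n$ annihilation and creation operators on $L^2(\R^{2n})$. Dot products are always bilinear. The number operators $N=a^\dagger\cdot a$ and $N'=b^\dagger\cdot b$ are exchanged by $\tau\mapsto-\tau$. With $Z_\pm=2\sqrt r\,z_\pm$,
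\begin{equation}\label{Z}
Z_+=a+b^\dagger,\qquad Z_-=a^\dagger+b,\qquad 2r|z|^2=N+N'+n+a\cdot b+a^\dagger\cdot b^\dagger .
\end{equation}
We denote by $\psi_k$ the component of $\psi$ in the level $N=k$, and by $\Pi_k$ the projection on the levels $\le k$. A sequence $\Lambda=(\Lambda_k)$ acts by $\Lambda\psi=\sum\Lambda_k\psi_k$, and $\|\psi\|_\Lambda^2=\ip\psi{\Lambda\psi}$.

Let $\omega_1,\dots,\omega_{m-1}$ be an orthonormal basis of $\omega^\perp$, and put $E_j=iJ_{\omega_j}$, $\partial_j=\omega_j\cdot\nabla_\tau$. Each $E_j$ is antisymmetric and exchanges the two eigenspaces. Differentiating $4r(2N+n)=-\triangle_z-4iJ_\tau z\cdot\nabla_z+4r^2|z|^2$, we get
\begin{equation}\label{dN}
2r\,\partial_rN=a\cdot b+a^\dagger\cdot b^\dagger,\qquad 2r\,\partial_jN=a^\dagger\cdot E_jb+b^\dagger\cdot E_ja .
\end{equation}
Both operators join adjacent levels only. For a fixed sequence $\Lambda$, the derivative of the operator $\Lambda$ is therefore obtained by multiplying the blocks joining the levels $k$ and $k+1$ by $\Lambda_{k+1}-\Lambda_k$.

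Suppose $\beta>0$. The Fourier transform of $(\nu_0^2+|t|^2)^{-\alpha}$ in $t$ is a positive multiple of $\int_r^\infty(\xi^2-r^2)^{\beta-1}e^{-\xi\nu_0}d\xi$. By Mehler's formula, twisted convolution with $e^{-\xi|z|^2}$ acts on the level $k$ as $\pi^n(\xi-r)^k(\xi+r)^{-k-n}$. Parseval's theorem gives
\begin{equation}\label{par}
\ip f{Kf}=C_{\alpha}'\iint\|\hat f(\cdot,r\omega)\|_c^2\;r^{m-1-s}drd\omega,\qquad c_k=\frac{\Gamma(A)}{\Gamma(B)},
\end{equation}
with $C_\alpha'>0$. Here and below, $A=A_k=k+\beta$ and $B=B_k=A+s$. In particular $K$ is strictly positive definite.

The Laguerre functions $\varphi_k=L_k^{n-1}(2r|z|^2)e^{-r|z|^2}$ satisfy $a\varphi_{k+1}=-b^\dagger\varphi_k$, and their generating function gives in the same way
\begin{equation}\label{bub}
\widehat{W^{-\gamma}}=\mathrm{const}\cdot r^n\sum_kF_k\varphi_k,\qquad F_k=\int_r^\infty(\xi-r)^{B-1}(\xi+r)^{-A}e^{-\xi}d\xi .
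\end{equation}
Formulas \eqref{par} and \eqref{bub} are known; see \cite{RT} and \cite[Section 2]{WY}.

\section{The proof of Theorem \ref{t2}}
In this section $\beta\ge m+4$, and either $s\ge3m+27$ or $n\ge C_0m$. For real $f\in L^p$ put
$$\mathcal M(f)=\sum_i\ip{\zeta_if}{K\zeta_if}-\theta\ip f{Kf}.$$
Here is the plan. As in \cite{FL}, the second variation gives $\mathcal M\le0$ at a centered extremal. We prove that $\mathcal M\ge0$, with equality only for multiples of $W^{-\gamma}$. On the Fourier side, we first complete a square with weights $w^\pm$, chosen so that the square vanishes at $W^{-\gamma}$. Next we integrate by parts in $\tau$. Lastly we absorb the terms produced by the angular derivatives.

Let $f\in C_c^\infty(\G)$ and $\phi=f/W$, and define
$$\psi^\pm=(1+|z|^2\mp\partial_r)\hat\phi,\qquad\chi=(\chi^j)_{j=1}^{m-1}=(-\partial_j\hat\phi)_{j=1}^{m-1}.$$
For a vector operator $Z$ we abbreviate $EZ\chi=\sum_jE_jZ\chi^j$. The transform of $\zeta'f/2$ is $z_+\psi^++z_-\psi^-+Ez\chi$. By \eqref{par}, $\mathcal M(f)=C_\alpha'\iint\mathsf M\,r^{m-2-s}drd\omega$, where
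\begin{equation}\label{M}
\mathsf M=\frac{rs}\gamma\|\hat f\|_c^2+4r\|\chi\|_c^2+\sum_\pm\Big(2r\|\psi^\pm\|_c^2-2r\re\ip{\hat f}{c\psi^\pm}+\|Z_\pm\psi^\pm+EZ_\mp\chi\|_c^2\Big).
\end{equation}

For $k\ge-1$ let $G_k=\int_r^\infty(\xi-r)^B(\xi+r)^{-A}e^{-\xi}d\xi$, and for $k\ge0$ put
$$\xi_k^-=G_k/F_k,\qquad\xi_k^+=G_{k-1}/F_k=\xi_k^-+2r,\qquad w_k^\pm=sc_k/\xi_k^\pm .$$
This choice is dictated by the special function $f=W^{-\gamma}$, for which $\psi_k^\pm=\xi_k^\pm\hat f_k/2\gamma$. We also write
$$D_k=c_k-c_{k+1},\quad d_k=w_k^--w_k^+,\quad w_k=\frac{w_k^++w_k^-}2,\quad\kappa_k=\frac{\xi_k^+}{\xi_k^-},\quad\ve_k=\frac{\kappa_k-1}{\kappa_k+1},$$
so that $w_k^\pm=(1\mp\ve_k)w_k$. A prime on these sequences means $\partial_r$, and an omitted index is $k$.

\begin{prop}\label{p1}
For all $k\ge0$ and $r>0$,
\begin{gather}
w_k^--w_{k+1}^+=D_k,\qquad r(\xi^-)'=\xi^+(\xi^--s)-2rA,\label{s1}\\
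\xi^-\ge s+A(1-1/\kappa),\qquad\xi^+\ge s+B(\kappa-1),\qquad1\le\xi^\pm_{k+1}/\xi_k^\pm\le1+1/A,\label{s2}\\
0<w^\pm\le c,\qquad0<d_{k+1}\le d_k\le D_k,\qquad rd_k'\le d_k.\label{s3}
\end{gather}
\end{prop}
\begin{proof}
Integration by parts gives $G_k=BF_k-AF_{k+1}$, which is the first identity, as $c_{k+1}/c_k=A/B$. The second follows from $rF_k'=(s-r)F_k-G_k$ and $G_{k-1}'=-G_{k-1}-2(A-1)F_k$.

Both $F_k$ and $G_k$ are moments of $(\xi-r)/(\xi+r)$, hence log-convex in $k$. So $2r/\xi_k^-=G_{k-1}/G_k-1$ and $(\xi_k^--s)/A_k=1-F_{k+1}/F_k$ decrease. This gives the last part of \eqref{s2}. The first two parts follow from $F_{k+1}/F_k=\xi_k^-/\xi_{k+1}^+\le1/\kappa_k$.

Finally, $d_k=2rsc_k/(\xi_k^+\xi_k^-)$ and $D_k-d_k=w_k^+-w_{k+1}^+$. Since $(\xi^-)'\ge0$ by \eqref{s1} and \eqref{s2}, we get \eqref{s3}.
\end{proof}

Set $\tilde\psi_k^+=\psi_k^+/G_{k-1}$ and $\tilde\psi_k^-=\psi_k^-/G_k$, and introduce
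\begin{align*}
P_k^\pm&=\|\Pi_kZ_\pm\tilde\psi^\pm\|^2,&S_k^\pm&=\|\Pi_kZ_\mp\tilde\psi^\pm\|^2,\\
R_k^\pm&=\ip{a\psi^\pm_{k+1}}{Eb\chi_k},&T_k^\pm&=\ip{b\psi_k^\pm}{Ea\chi_{k+1}},\\
Y_k^+&=Eb\chi_k+(1-\ve_k)Ea^\dagger\chi_{k-1},&Y_k^-&=Eb^\dagger\chi_k+(1+\ve_k)Ea\chi_{k+1},\\
\mathsf a_k&=\|Ea\chi_k\|^2,&\mathsf a_k^\dagger&=\|Ea^\dagger\chi_k\|^2 .
\end{align*}
Here $\chi_{-1}=0$ and $\mathsf a_0=0$. The sign $\simeq$ means that the difference of the two sides has integral zero against $r^{m-2-s}drd\omega$, as an improper integral in $r$.

\begin{prop}\label{p2}
We have $\mathsf M\simeq\mathsf S+\mathsf L+\mathsf C+\mathsf X$, where
\begin{align*}
\mathsf S&=\frac{r\gamma}s\Big\|\frac s\gamma c\hat f-w^+\psi^+-w^-\psi^-\Big\|_{1/c}^2+\frac{r(\gamma-2\delta)}s\|w^+\psi^+-w^-\psi^-\|_{1/c}^2,\\
\mathsf L&=\sum_k\big[D_kG_k^2(P_k^++P_k^-)+d_kG_{k-1}G_kS_k^++d_{k+1}G_kG_{k+1}S_k^-\big],\\
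\mathsf C&=\re\sum_k\big[(2D_k-d_k)R_k^+-d_{k+1}R_k^-+(2D_k-d_{k+1})T_k^--d_kT_k^+\big],\\
\mathsf X&=\sum_k\Big[w_k\big(\|Y_k^+\|^2+\|Y_k^-\|^2\big)+g_k\|\chi_k\|^2\\
&\qquad\quad-\tfrac12\big((1+\ve_{k-1})d_{k-1}-d_k\big)\mathsf a_k-\tfrac12\big(d_k-(1-\ve_{k+1})d_{k+1}\big)\mathsf a_k^\dagger\Big],
\end{align*}
and $g_k=(\xi_k^++\xi_k^-+s+3-m)d_k-rd_k'$.
\end{prop}
\begin{proof}
Put $\Lambda^\pm=c-w^\pm$. Then $\Lambda^+_{k+1}=\Lambda_k^-$ and $\Lambda_k^+-\Lambda_k^-=d_k$. In \eqref{M} split $\ip{\hat f}{c\psi^\pm}=\ip{\hat f}{w^\pm\psi^\pm}+\ip{\hat f}{\Lambda^\pm\psi^\pm}$, and in the last term substitute
\begin{equation}\label{f}
\hat f=\big((1+|z|^2)^2-\triangle_\tau\big)\hat\phi=(1+|z|^2\pm\partial_r)\psi^\pm+\frac\delta r(\psi^+-\psi^-)+\frac1r\operatorname{div}_\omega\chi .
\end{equation}
Let $l_k(\psi)=2\re\ip{a\cdot b\,\psi_{k+1}}{\psi_k}$. For $\Lambda$ equal to either of $\Lambda^\pm$, formulas \eqref{Z} and \eqref{dN} give
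\begin{multline}\label{ibp}
2r\re\ip{(1+|z|^2\pm\partial_r)\psi}{\Lambda\psi}\simeq\sum_k\tfrac12\big(\Lambda_k+\Lambda_{k+1}\pm(\Lambda_k-\Lambda_{k+1})\big)l_k(\psi)\\
+\sum_k\big\langle\big[(2r+k+n+N')\Lambda_k\mp r\Lambda_k'\mp(2\delta-s)\Lambda_k\big]\psi_k,\psi_k\big\rangle .
\end{multline}
The boundary term is at most $r^{m-1-s}\|\psi\|_c^2$, with $\psi=\psi^\pm$ or $\chi$. It decays rapidly at infinity. It is $O(r^{m-1})$ at $0$, because the operator $r^{-s}c$ has a kernel bounded by a multiple of the locally integrable function $|z-z'|^{2m-4\alpha}$. Next, $\partial_j\psi^\pm=-(1+|z|^2\mp\partial_r\mp1/r)\chi^j$. Integrating by parts in $\omega$ and using \eqref{dN}, we get
\begin{multline}\label{ang}
-2\re\ip{\operatorname{div}_\omega\chi}{\Lambda^\pm\psi^\pm}\simeq-2r\re\ip{(1+|z|^2\mp\partial_r\mp1/r)\chi}{\Lambda^\pm\chi}\\
-\sum_k(\Lambda_k^\pm-\Lambda_{k+1}^\pm)\re(R_k^\pm+T_k^\pm).
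\end{multline}
We now sort the terms.

\emph{Terms without $\chi$.} The expression $\mathsf S$ accounts for all remaining terms containing $\hat f$, and for the product $2\delta\re\ip{\psi^+}{d\psi^-}$ coming from \eqref{f}. What is left is
\begin{equation}\label{L}
\sum_k\Big[\sum_\pm\ip{(\mathsf e_k^\pm+w_k^\pm N')\psi_k^\pm}{\psi_k^\pm}+w_k^+l_k(\psi^+)+w_{k+1}^-l_k(\psi^-)\Big],
\end{equation}
where, by \eqref{s1} and $\gamma-\delta=B-k$,
\begin{align*}
\mathsf e_k^+&=2rw^++kc_{k-1}+nc_k-(k+n+s)\Lambda^++r(\Lambda^+)'-2r(\gamma-\delta)w^+/\xi^+\\
&=kD_{k-1}+(k+n)w_k^+/\kappa_k,\\
\mathsf e_k^-&=2rw^-+(k+n)(c_{k+1}-\Lambda^-)+s\Lambda^--r(\Lambda^-)'-2r(\gamma-\delta)w^-/\xi^-\\
&=k(\kappa_k-1)w_k^-+(k+n)w_{k+1}^+ .
\end{align*}
On the other hand, with $\pi_k=\sum_{j\ge k}D_jG_j^2$ and $\pi_k^*=\sum_{j>k}d_jG_{j-1}G_j$,
$$\mathsf L=\sum_k\Big[\pi_k\sum_\pm\|(Z_\pm\tilde\psi^\pm)_k\|^2+\pi^*_{k-1}\|(Z_-\tilde\psi^+)_k\|^2+\pi_k^*\|(Z_+\tilde\psi^-)_k\|^2\Big].$$
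Since $w_k^+G_{k-1}=w_k^-G_k$, the sum $\pi_k+\pi_k^*$ telescopes to $w_k^-G_k^2$. Expanding the squares by \eqref{Z}, we obtain exactly \eqref{L}.

\emph{Mixed terms.} Antisymmetry of $E_j$ gives $a^\dagger\cdot E_ja^\dagger=b\cdot E_jb=0$ and $b\cdot E_ja^\dagger=-a^\dagger\cdot E_jb$, together with the adjoint relations. So the sums over levels telescope:
\begin{equation}\label{tel}
\ip{\Pi_kZ_+\psi^\pm}{EZ_-\chi}=R_k^\pm,\qquad\ip{\Pi_kZ_-\psi^\pm}{EZ_+\chi}=T_k^\pm .
\end{equation}
The mixed terms in \eqref{M} are thus $2\re\sum D_k(R_k^++T_k^-)$. Adding those in \eqref{ang} gives $\mathsf C$.

\emph{Terms quadratic in $\chi$.} Put
$$\mathsf b_k=\|Eb\chi_k\|^2+\|Eb^\dagger\chi_k\|^2,\quad l_k^-=2\re\ip{Eb^\dagger\chi_k}{Ea\chi_{k+1}},\quad l_k^+=2\re\ip{Ea^\dagger\chi_k}{Eb\chi_{k+1}}.$$
The pointwise identity $|Ez\chi|=|z||\chi|$ yields $l_k^++l_k^-=2l_k(\chi)$ and $\mathsf a_k+\mathsf a_k^\dagger+\mathsf b_k=2\ip{(k+n+N')\chi_k}{\chi_k}$. Also $4rw_k=(\xi_k^++\xi_k^-)d_k$. Hence \eqref{M}, \eqref{ibp} and \eqref{ang} contribute
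$$\sum_k\big[w_k\mathsf b_k+w_k^-l_k^-+w_{k+1}^+l_k^++c_{k-1}\mathsf a_k+c_{k+1}\mathsf a_k^\dagger-(c_k-w_k)(\mathsf a_k+\mathsf a_k^\dagger)+g_k\|\chi_k\|^2\big].$$
Completing the squares $w_k\|Y_k^\pm\|^2$ turns this into $\mathsf X$.
\end{proof}

\begin{prop}\label{p3}
For every $\tau\ne0$,
$$\mathsf L+\mathsf C+\mathsf X\ge\sum_k\Big[d_k\|\chi_k\|^2+\tfrac12d_{k+1}G_kG_{k+1}S_k^-\Big].$$
\end{prop}
\begin{proof}
\emph{Step 1: the mixed terms.} Let
$$U_k=\sum_{j\le k}\|Y_j^+\|^2\prod_{i=j+1}^k(1-\ve_i)^2,\qquad V_k=\sum_{j\le k}\|Y_j^-\|^2\prod_{i=j}^k(1+\ve_i)^{-2}.$$
Summation by parts gives
\begin{align*}
\sum w_k\|Y_k^+\|^2&=\sum\Big(D_k-\frac{d_k}2+\frac{d_{k+1}}{1+\kappa_{k+1}}\Big)U_k,\\
\sum w_k\|Y_k^-\|^2&=\sum\Big(D_k-\frac{d_{k+1}}2+\frac{(1+\ve_k)d_k}2\Big)V_k .
\end{align*}
The identities \eqref{tel} hold for arbitrary functions, and each right side involves only one level of $\psi^\pm$ and one of $\chi$. So we may rescale the other levels freely. We use $\tilde\psi^\pm$ in place of $\psi^\pm$. We multiply $\chi_j$ by $\prod_{i=j+1}^k(1-\ve_i)$ in the first identity, and by $\prod_{i=j}^k(1+\ve_i)^{-1}$ in the second. The Cauchy--Schwarz inequality gives
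$$|R_k^+|^2\le G_k^2P_k^+U_k,\quad|R_k^-|^2\le G_{k+1}^2S_k^-U_k,\quad|T_k^-|^2\le G_k^2P_k^-V_k,\quad|T_k^+|^2\le G_{k-1}^2S_k^+V_k .$$
The last bound also holds with $\mathsf a_{k+1}$ in place of $V_k$, since $T_k^+=G_{k-1}\ip{(Z_-\tilde\psi^+)_k}{Ea\chi_{k+1}}$. Using \eqref{s3}, we deduce
\begin{align*}
(2D_k-d_k)|R_k^+|&\le D_kG_k^2P_k^++(D_k-\tfrac34d_k)U_k,\\
d_{k+1}|R_k^-|&\le\tfrac12d_{k+1}G_kG_{k+1}S_k^-+\tfrac12d_{k+1}\kappa_{k+1}^{-1}U_k,\\
(2D_k-d_{k+1})|T_k^-|&\le D_kG_k^2P_k^-+(D_k-\tfrac34d_{k+1})V_k,\\
d_k|T_k^+|&\le d_kG_{k-1}G_kS_k^++\tfrac14d_kV_k+\tfrac14(\kappa_k-1)d_k\mathsf a_{k+1}.
\end{align*}
Therefore
\begin{equation}\label{st1}
\mathsf L+\mathsf C+\mathsf X\ge\sum_k\Big[\tfrac12d_{k+1}G_kG_{k+1}S_k^-+\tfrac14d_k(U_k+V_k)+g_k\|\chi_k\|^2-d_k(u_k\mathsf a_k+v_k\mathsf a_k^\dagger)\Big],
\end{equation}
where
$$2u_k=\Big(1+\ve_{k-1}+\frac{\kappa_{k-1}-1}2\Big)\frac{d_{k-1}}{d_k}-1,\qquad2v_k=1-(1-\ve_{k+1})\frac{d_{k+1}}{d_k}.$$

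\emph{Step 2: two Clifford estimates.} We claim that
\begin{equation}\label{cl}
\mathsf a_k+\mathsf a_k^\dagger\le2(k+n)\|\chi_k\|^2,\qquad\mathsf a_k\le2(k+m)\|\chi_k\|^2 .
\end{equation}
By the commutation relations, $\mathsf a_k+\mathsf a_k^\dagger-2k\|\chi_k\|^2$ is the quadratic form whose matrix consists of the traces of $E_iE_j$ over one eigenspace of $iJ_\omega$. This matrix is dominated by that of the full traces, which is $2nI$.

Next, $\mathsf a_k=k\|\chi_k\|^2+\sum_{i\ne j}\ip{\chi_k^i}{L_{ij}\chi_k^j}$ with $L_{ij}=a^\dagger\cdot E_iE_ja$. The sum is empty if $m=2$. Otherwise the $\frac12L_{ij}$ represent $\mathfrak{so}(m-1)$. The level $k$ is a multiple of the $k$th symmetric power of a sum of spin representations, so every highest weight $\mu$ in it has coordinates of modulus at most $k/2$. Up to sign, the matrix $(L_{ij})$ is the Casimir operator of the tensor product with the vector representation, minus the Casimir operators of the two factors. Its eigenvalues are thus of the form
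$$\pm\big(2e\cdot(\mu+\varrho)+|e|^2-(m-2)\big),$$
where $e$ is zero or a signed coordinate vector, and the half sum $\varrho$ of positive roots has coordinates in $[0,(m-3)/2]$. They are at most $k+2m$, which proves \eqref{cl}.

\emph{Step 3: the diagonal terms.} Put $A^*=A-4$. By \eqref{s2} and $(A-1)^4\ge A^3A^*$,
$$2u_k\le2\bar u:=\Big(1+\ve+\frac{\kappa-1}2\Big)\frac B{A^*}-1,\qquad2v_k\le2\bar v:=1-(1-\ve)\frac{A^*}B .$$
Here $\bar u\ge\bar v$ and $0\le\bar v\le\frac12$. Since $k+m\le A^*$ and $k+n\le A^*+B+3$, \eqref{cl} gives
$$u_k\mathsf a_k+v_k\mathsf a_k^\dagger\le\big(2A^*\bar u+(2B+6)\bar v\big)\|\chi_k\|^2\le\Big(2s+11+\ve(A+B)+\frac{\kappa-1}2B\Big)\|\chi_k\|^2 .$$
By Proposition \ref{p1}, $g_k/d_k\ge\xi^-+2s+B(\kappa-1)+2-m$. Moreover
$$\ve(A+B)-\frac{\kappa-1}2B=\ve A-\frac{\kappa-1}2\ve B\le\frac{3-\kappa}2\ve A\le\frac9{16}A\Big(1-\frac1\kappa\Big)\le\frac9{16}\xi^- .$$
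So the last two terms in \eqref{st1} add up to at least $(\frac7{16}\xi_k^--m-9)d_k\|\chi_k\|^2$. As $\xi_k^-\ge s$, the proposition follows when $s\ge3m+27$.

\emph{Step 4: the case $s<3m+27$, $n\ge C_0m$.} For large $C_0$ it suffices to prove, with an absolute constant $C$, that
\begin{equation}\label{har}
n\sum_kd_k\|\chi_k\|^2\le C\mathcal H,\qquad\mathcal H:=\sum_kd_k\big(U_k+V_k+(\xi_k^-+2)\|\chi_k\|^2\big).
\end{equation}
Now $\beta\ge n/3\ge s+2$. The sequence $\vartheta_k=\ve_k+(s+2)/A_k$ decreases and is at most $2$. By \eqref{s2},
$$A_k\vartheta_k\le\xi_k^-+2,\qquad\vartheta_k/\vartheta_{k+1}\le1+1/A_k,\qquad d_k/d_{k+1}\le e^{(s+2)/A_k}.$$
In $\sum d_kU_k$ and $\sum d_kV_k$, the coefficient of $\|Y_j^\pm\|^2$ is a series with first term at least $d_j/4$ and ratios at least $1-2\vartheta_j$. It is therefore at least $d_j/8\vartheta_j$.

Put $\eta_k=(d_k/\vartheta_k)^{1/2}\chi_k$, so that $\sum A_k\vartheta_k^2\|\eta_k\|^2\le\mathcal H$. Consecutive values of $d_k/\vartheta_k$ have ratio $e^{O(\vartheta_k)}$. By \eqref{cl},
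$$\big\|(EZ_\mp\eta)_k-(d_k/\vartheta_k)^{1/2}Y_k^\pm\big\|^2\le CA_k\vartheta_k^2\|\eta_{k\mp1}\|^2 .$$
Since $|Ez\eta|=|z||\eta|$, it follows that $\|Z_+\eta\|^2+\|Z_-\eta\|^2\le C\mathcal H$. Now divide the identity
$$\ip{(Z_-\eta)_{k+1}}{a^\dagger\eta_k}-\ip{a\eta_{k+1}}{(Z_+\eta)_k}=(k+n)\|\eta_k\|^2-(k+1)\|\eta_{k+1}\|^2$$
by $k+n$, sum over $k$ and apply the Cauchy--Schwarz inequality. The result is
$$\frac{(n-1)^2}2\sum_k\frac{\|\eta_k\|^2}{k+n-1}\le\|Z_+\eta\|^2+\|Z_-\eta\|^2\le C\mathcal H .$$
Since $n\vartheta_k\le n^2/A_k+A_k\vartheta_k^2$, we obtain \eqref{har}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t2}}]
We first recall why an extremal exists (cf.\ \cite{L,FL}). Hedberg's splitting of the kernel \cite{He} and the maximal theorem give
$$\|Kf\|_{p'}\le C_{\G,\lambda}\|f\|_p^\theta\Big(\sup_{x,R}R^{-\lambda/2}\int_{|y^{-1}x|<R}|f(y)|dy\Big)^{1-\theta}.$$
So $K:L^p\to L^{p'}$ has a finite norm $\mathcal C$. By positive definiteness there are $f_j\ge0$ with $\|f_j\|_p=1$ and $\ip{f_j}{Kf_j}\to\mathcal C$. By the last inequality we may translate and dilate them so that a subsequence has a weak limit $f\ne0$. Then $Kf_j\to Kf$ in $L^1_{\rm loc}$, and $Kf_j-\mathcal Cf_j^\theta\to0$ in $L^{p'}$ by uniform convexity. A further subsequence converges almost everywhere, and $Kf=\mathcal Cf^\theta$. Hence $\|f\|_p^p\le\|f\|_p^2$, so $\|f\|_p=1$ and $f$ is an extremal.

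As $K$ is strictly positive definite and has a positive kernel, every extremal pair consists of multiples of one extremal $f\ge0$ with $\|f\|_p=1$. By Lemma \ref{center} we may assume $\int\zeta f^p=0$. The second variation along $\zeta_if$ gives $\ip{\zeta_if}{K\zeta_if}\le\theta\mathcal C\int\zeta_i^2f^p$. Summing over $i$, we get $\mathcal M(f)\le0$.

Approximate $f$ in $L^p$ by functions in $C_c^\infty$. Then $\mathcal M$ converges, and so do $\hat f$, $\psi^\pm$ and $\chi$ in the norm \eqref{par}. Since $\gamma>2\delta$, Propositions \ref{p2} and \ref{p3} force, for almost every $\tau$ and all $k$,
\begin{equation}\label{eq}
\chi=0,\qquad\psi_k^\pm=\frac{\xi_k^\pm}{2\gamma}\hat f_k,\qquad\frac{a\hat f_{k+1}}{F_{k+1}}=-\frac{b^\dagger\hat f_k}{F_k}.
\end{equation}
The first two relations give $-\nabla_\tau\hat\phi=\tau\hat f/2\gamma$ for $\tau\ne0$. Thus $\nabla_tf+2\gamma tf/W$ has its transform supported in $\tau=0$. Being a sum of $L^p$ functions and their derivatives, it vanishes. So $f=\Psi(z)W^{-\gamma}$ for some function $\Psi$.

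By induction on $k$, the third relation shows that $\hat f_k$ has no component with $N'<k$. But $\hat f$ is even in $\tau$, so it has no component with $N'>N$ either. In particular $\hat f_0$ is a multiple of $\varphi_0$. Since $a$ is injective on the levels $k\ge1$, \eqref{eq} and \eqref{bub} show that $\hat f(\cdot,\tau)$ is a multiple of the positive function $\widehat{W^{-\gamma}}(\cdot,\tau)$. Hence $\Psi$ is constant.

Finally, $|1-\zeta''|^2=4|q|^2/W$, so $KW^{-\gamma}(0)=4^\alpha VH(\alpha)$. Evaluating $Kf=\mathcal Cf^\theta$ at the origin gives $\mathcal C=C_\lambda$.
\end{proof}

\section{Small exponents and the logarithmic inequality}
The Clifford relations force $2^{\lfloor m/2\rfloor}\le2n$, so $m=O(\log n)$. For large $n$, Theorem \ref{t2} therefore covers all $\lambda\ge6m+14$. In this section $n$ is large and $0<\lambda<6m+14$. The letters $c,C$ denote positive absolute constants, and $X\lesssim Y$ means $X\le(\log n)^CY$. We fix
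$$\epsilon=n^{-1/8},\qquad\epsilon_1=\epsilon^{1/6},\qquad\epsilon_2=\epsilon^{1/18},\qquad\Delta(x,y)=\frac{4|\nu(x,y)|^2}{W(x)W(y)}.$$

The Euler--Lagrange equation in Theorem \ref{t2} says that $\int\Delta(x,y)^{-a}d\sigma(y)=H(a)$ for all $x$ and all $a$ in an interval. By uniqueness for the Mellin transform, $\Delta(x,\cdot)$ has the law of $|1-\zeta''|^2$. So $\Delta\le4$, and the formula holds for all $a<\rho/2$. From \eqref{H}, $|\log H(a)|\le C(a^2+m|a|)/n$ for $|a|\le n/4$. Hence, for $n^{-1/4}\le u\le c$,
\begin{equation}\label{tail}
\sigma\{|\log\Delta(x,\cdot)|>u\}\le Ce^{-cnu^2}.
\end{equation}
By concentration on the sphere, the same bound holds for $|\zeta''|$, $|\zeta\cdot e|$ and $|[\hat z,e]|$, where $e$ is any unit vector.

Let $f_1,f_2\ge0$ satisfy
\begin{equation}\label{hyp}
\|f_1\|_p=\|f_2\|_p=1,\qquad\ip{f_1}{Kf_2}\ge C_\lambda .
\end{equation}
Write $d\mu_i=f_i^pdx=e^{\rho\ell_i}d\sigma$, $u_i=e^{\gamma\ell_i}$ and $\Delta_\mu=\Delta e^{\ell_1(x)+\ell_2(y)}$. Then $d\mu_i=u_i^pd\sigma$, and \eqref{hyp} becomes
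\begin{equation}\label{hyp2}
\iint\Delta^{-\alpha}u_1u_2\,d\sigma d\sigma=\iint\Delta_\mu^{-\alpha}d\mu_1d\mu_2\ge H(\alpha).
\end{equation}
We have $(X^{-\alpha}-1)_+\le\alpha n^{-1/2}X^{-\sqrt n}$ for $X>0$. So Theorem \ref{t2}, with the exponent $4\sqrt n$ in place of $\lambda$, gives for any measurable sets $\Omega_1,\Omega_2$
\begin{equation}\label{big}
\iint_{\Omega_1\times\Omega_2}(\Delta_\mu^{-\alpha}-1)_+d\mu_1d\mu_2\le C\alpha n^{-1/2}\big(\mu_1(\Omega_1)\mu_2(\Omega_2)\big)^{1/2}.
\end{equation}

The proof of Theorem \ref{t1} rests on two lemmas. The first places the pair near the expected extremal, and the second describes the kernel there.

\begin{lem}\label{l1}
After a common translation and dilation, $\int\zeta u_1d\sigma=0$ and $\mu_i\{\ell_i>\epsilon_1\}\le C\epsilon$ for $i=1,2$.
\end{lem}

\begin{lem}\label{l2}
Write $\zeta=\zeta(x)$, $\eta=\zeta(y)$ and $\varpi^2=|\zeta''|^2+|\eta''|^2+\sum_{i,j=0}^m(e_i\hat z\cdot e_j\hat z')^2$. The kernel $\mathcal E=\Delta^{-\alpha}-H(\alpha)-2\alpha\,\zeta\cdot\eta$ satisfies
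$$\mathcal E=1-H(\alpha)+2\alpha(\alpha+1)(\hat z\cdot\hat z')^2-\alpha|[\hat z,\hat z']|^2+\mathcal R,\qquad|\mathcal R|\lesssim\alpha\varpi^3(1+\Delta^{-\alpha-1}).$$
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{l1}}]
By \eqref{hyp2} and \eqref{big}, $\iint(1-\Delta_\mu^{-\alpha})_+d\mu_1d\mu_2\le C\alpha n^{-1/2}$. Call a pair $(x,y)$ good if $\Delta_\mu\le e^\epsilon$. With $h_i=We^{-\ell_i}/4$, so that $f_i^p=V^{-1}(4h_i)^{-\rho}$, this means
$$|\nu(x,y)|^2\le4e^\epsilon h_1(x)h_2(y).$$
The other pairs have measure at most $C\epsilon^3$. Let $\Omega_i$ be the set of points with $f_i>0$ whose bad partners have $\mu_{3-i}$-measure at most $\epsilon^2$. Then $\mu_i(\Omega_i)\ge1-C\epsilon$.

If $(x,y)$ is good and $h_2(y)>32h_1(x)$, then $W_{h,x}(y)\le2h_2(y)$ for $h=16h_1(x)$. For fixed $x$, such $y$ therefore have $\mu_2$-measure at most $2^{-\rho}$. The same holds with the roles exchanged. Dilate so that $1$ is a $\mu_1$-median of $h_1$, and translate a point of $\Omega_1$ with $h_1\le1$ to the origin. Then $\frac1{32}\le h_2\le32$ and $|q'|\le16$ outside a set of $\mu_2$-measure $C\epsilon$. So there are $h_*\in[\frac1{32},32]$ and a set $\Omega$ with $\mu_2(\Omega)\ge c\epsilon$, on which $|q'|\le16$ and $h_*\le h_2\le e^\epsilon h_*$. Also $h_1\ge h_*/32$ on $\Omega_1$.

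Condition $\mu_2$ on $\Omega$. Let $y_0$ be the mean of $(z',t')$, and let $h$ be the total variance of $z'$. Since $V=(\pi e/4n)^ne^{O(m\log n)}$, the density of $z'$ is at most $(n/\pi eh_*)^ne^{O(\log^2n)}$. Its entropy is at most the Gaussian value $n\log(\pi eh/n)$. Therefore $h\ge(1-\epsilon)h_*$.

Because $\nu$ is affine in $(z',q')$, the mean of $\nu(x,\cdot)$ over $\Omega$ is $h+\nu(x,y_0)$. Let $x\in\Omega_1$. Then $|\nu(x,\cdot)|\le2e^\epsilon\sqrt{h_1(x)h_*}$ outside a fraction $C\epsilon$ of $\Omega$. As $\Omega$ has bounded diameter, $|\nu(x,\cdot)|\le C\sqrt{h_1(x)h_*}$ on all of $\Omega$. Hence $W_{h,y_0}\le4(1+C\epsilon)h_1$ on $\Omega_1$. Moving $(h,y_0)$ to $(1,0)$, we get $\ell_1\le C\epsilon$ on $\Omega_1$.

It follows that the sets in \eqref{tail} and its analogues have $\mu_1$-measure $O(\epsilon)$ when $u$ is a large multiple of $\sqrt\epsilon$. Also $\mu_1\{\ell_1<-\epsilon\}\le e^{-\rho\epsilon}$. So each $y\in\Omega_2$ has a good partner $x$ with $\ell_1(x)\ge-\epsilon$ and $\log\Delta(x,y)\ge-C\sqrt\epsilon$. This gives $\ell_2\le C\sqrt\epsilon$ on $\Omega_2$.

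Now consider $\Theta(h,y)=\int(W/W_{h,y})^\alpha u_1d\sigma$ on the Euclidean ball of radius $R=\epsilon^{1/5}$ about $(1,0)$. On this ball $|\log(W_{h,y}/W)|\le CR$ for all $x$. Fix $(h,y)$ on its boundary. Outside a set of $\mu_1$-measure $C\epsilon$ we have $|q-1|+|[z,z']|\le C\sqrt\epsilon$, and then
$$\frac{W_{h,y}}W=\frac{(1+h+|z'|^2)^2+|t'|^2}{4h}+O(\sqrt\epsilon)\ge1+cR^2 .$$
By H\"older's inequality the exceptional set has $u_1\sigma$-measure at most $C\sqrt\epsilon$, while $\int u_1d\sigma=\int e^{-\alpha\ell_1}d\mu_1\ge\frac12$. So $\Theta(h,y)-\Theta(1,0)\le-c\alpha R^2+C\alpha\sqrt\epsilon<0$, and $\Theta$ has an interior maximum. Moving it to $(1,0)$ gives $\int\zeta u_1d\sigma=0$ and changes $\ell_i$ by $O(R)$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{l2}}]
Expand $|q+\bar q'-2[z,z']|^2$ and use $2(q+\bar q')=(1+q)(1+\bar q')-(1-q)(1-\bar q')$. This gives
$$\Delta=1-2\zeta\cdot\eta+|\zeta''|^2|\eta''|^2+|\zeta'|^2|\eta'|^2|[\hat z,\hat z']|^2+\frac{8\,(1-\bar q)z\cdot(1-\bar q')z'}{W(x)W(y)}.$$
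The last term has modulus at most $2|\zeta''||\eta''|\varpi$. For $\varpi\le c/m$ we thus have $\Delta=1-2\zeta\cdot\eta+|[\hat z,\hat z']|^2+O(\varpi^3)$ and $\zeta\cdot\eta=\hat z\cdot\hat z'+O(\varpi^2)$, and Taylor's formula applies. For $\varpi>c/m$ it is enough to note that $|\Delta^{-\alpha}-1|\le C\alpha(1+\Delta^{-\alpha-1})$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1}}]
The pair $u_1=u_2=1$ gives equality in \eqref{hyp2}, and the kernel is positive. So it suffices to show that every pair \eqref{hyp}, normalized as in Lemma \ref{l1}, has $u_1=u_2=1$. Put
$$\Phi(u)=\frac{u^p-1-p(u-1)}\theta\ge u\log u-u+1,\qquad\mathcal N_i=\int\Phi(u_i)d\sigma,\qquad\mathcal N=\mathcal N_1+\mathcal N_2 .$$
Then $\int u_id\sigma=1-\theta\mathcal N_i/p$, and
\begin{equation}\label{Phi}
\frac{(u-1)^2}{1+u}+|u-1|\log^+u\le C\Phi(u).
\end{equation}
Let $\mathcal E(\cdot,\cdot)$ be the bilinear form of $\mathcal E$ with respect to $\sigma$. It vanishes when either argument is constant. As $\int\zeta u_1d\sigma=0$, \eqref{hyp2} gives
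\begin{equation}\label{low}
\mathcal E(u_1-1,u_2-1)\ge H(\alpha)\Big(1-\int u_1d\sigma\int u_2d\sigma\Big)\ge c\,\alpha\mathcal N/n .
\end{equation}
We shall bound the left side by $o(1)\alpha\mathcal N/n$ as $n\to\infty$, uniformly in the group, in $\alpha$ and in the pair. This forces $\mathcal N=0$.

Write $u_i-1=v_i+b_i$, where $b_i$ is the restriction of $u_i-1$ to $\mathcal T_i=\{\ell_i>\epsilon_2\}$. Then $\int|v_i|d\sigma\le2$ and $\int b_id\sigma\le\mu_i(\mathcal T_i)\le C\epsilon$. Moreover
\begin{equation}\label{T}
c\alpha\epsilon_2\,\mu_i(\mathcal T_i)\le\int_{\mathcal T_i}(1-e^{-\alpha\ell_i})d\mu_i=\int_{\mathcal T_i}(u_i^p-u_i)d\sigma\le2\theta\mathcal N_i .
\end{equation}

\emph{The term $\mathcal E(b_1,b_2)$.} We have $\mathcal E\le C\alpha+(\Delta^{-\alpha}-1)_+$, and on $\mathcal T_1\times\mathcal T_2$,
$$(\Delta^{-\alpha}-1)_+u_1u_2\,d\sigma d\sigma\le\big[(\Delta_\mu^{-\alpha}-1)_++(1-e^{-\alpha\ell_1})+(1-e^{-\alpha\ell_2})\big]d\mu_1d\mu_2 .$$
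By \eqref{big} and \eqref{T}, $\mathcal E(b_1,b_2)\le C(\epsilon/\epsilon_2)\,\alpha\mathcal N/n$.

\emph{The mixed terms.} Fix $x$ and a large constant $C_1$, and let $Y=|\log\Delta|+|\zeta\cdot\eta|$. Where $Y\le C_1\sqrt{\epsilon_1}$, we have $|\mathcal E|\le C\alpha\sqrt{\epsilon_1}$. Where $C_1\sqrt{\epsilon_1}<Y\le C_1\sqrt{\epsilon_2}$, we have $|\mathcal E|\le\alpha$, and $|v_i|$ has integral $O(\epsilon)$ by \eqref{tail} and Lemma \ref{l1}. The remaining set contributes at most $\alpha e^{-n\epsilon_2}$, by \eqref{tail} and the bounds $|v_i|\le e^{\gamma\epsilon_2}$, $\|\mathcal E(x,\cdot)\|_{L^2(\sigma)}\le C\alpha$. Hence $\int|\mathcal E(x,\cdot)v_i|d\sigma\le C\alpha\sqrt{\epsilon_1}$. By \eqref{T},
$$|\mathcal E(b_1,v_2)|+|\mathcal E(v_1,b_2)|\le C(\sqrt{\epsilon_1}/\epsilon_2)\,\alpha\mathcal N/n .$$

\emph{The term $\mathcal E(v_1,v_2)$.} We use Lemma \ref{l2}. With $\Sigma_i=\int(\hat z\hat z^T-I/2n)v_id\sigma$,
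$$\iint(\hat z\cdot e_j\hat z')^2v_1v_2\,d\sigma d\sigma=\frac1{2n}\int v_1d\sigma\int v_2d\sigma+\operatorname{tr}(\Sigma_1e_j\Sigma_2e_j^T).$$
The total coefficient of $\int v_1d\sigma\int v_2d\sigma$ has modulus $\lesssim\alpha/n$, and $|\int v_1d\sigma|\lesssim\mathcal N/(n\epsilon_2)$ by \eqref{T}. So this product is harmless.

Let $\Sigma$ be a symmetric traceless matrix of Hilbert--Schmidt norm one, and put $Y=n|\hat z\cdot\Sigma\hat z|$. Comparison with a Gaussian vector through Jensen's inequality gives $\int e^{2cY}d\sigma\le C$. By \eqref{Phi}, the integral of $|v_i|Y$ over $\{cY\le\log^+u_i\}$ is at most $C\min(\mathcal N,n\epsilon_2)$. On the complement $|v_i|\le C\Phi(u_i)^{1/2}e^{cY/2}$, so the integral there is at most $C\sqrt{\mathcal N}$. Thus $\|\Sigma_i\|_{HS}^2\le C\epsilon_2\mathcal N/n$, and the traces contribute $\lesssim\epsilon_2\alpha\mathcal N/n$.

It remains to treat $\mathcal R$. The function $\varpi^2$ is a sum of $O(m^2)$ squares, each of a coordinate of a uniform point on a sphere of dimension at least $2n-1$. So $Y=cn\varpi^2/m^2$ satisfies $\iint e^{2Y}d\sigma d\sigma\le C$. Where $Y\le\log^+u_1+\log^+u_2$ and $v_1v_2\ne0$, we have $\varpi\lesssim\sqrt{\epsilon_2}$ and
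$$|\mathcal R|\lesssim\alpha\sqrt{\epsilon_2}\,(\log^+u_1+\log^+u_2)/n .$$
By \eqref{Phi}, this set contributes $\lesssim\sqrt{\epsilon_2}\,\alpha\mathcal N/n$. Elsewhere $|v_1v_2|\le C(\Phi(u_1)\Phi(u_2))^{1/2}e^{Y/2}$, and H\"older's inequality bounds the contribution by $C\mathcal N\|\mathcal R\|_{L^4(\sigma\otimes\sigma)}\lesssim\alpha\mathcal Nn^{-3/2}$.

All the bounds are $o(1)\alpha\mathcal N/n$. By \eqref{low}, $\mathcal N=0$ once $n$ exceeds an absolute constant, that is, $u_1=u_2=1$.
\end{proof}

\begin{cor}
Let $n\ge n_0$. For probability densities $f,g$ on $\G$ such that the integrals below converge absolutely,
$$\iint f(x)g(y)\log\frac1{|y^{-1}x|}\,dxdy\le\frac1{2Q}\int\big(f\log(Vf)+g\log(Vg)\big)dx+\frac{\log4+H'(0)}4,$$
with equality for $f=g=V^{-1}W^{-Q/2}$.
\end{cor}
\begin{proof}
Take $d\mu_1=fdx$ and $d\mu_2=gdx$. Jensen's inequality and Theorem \ref{t1} give $-\iint\log\Delta_\mu\,d\mu_1d\mu_2\le\alpha^{-1}\log H(\alpha)$, and we let $\alpha\to0$. For $\mu_1=\mu_2=\sigma$ the left side equals $H'(0)$.
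\end{proof}

\noindent\textbf{Remark.} For $0<s<n+1$, \eqref{par} shows that $K$ is a multiple of the inverse of the conformal power $\mathcal L_s$ of the sublaplacian. By duality, when $n\ge n_0$ the sharp Sobolev inequality of \cite{WY} extends from $0<s<1$ to all these orders. We have not computed $n_0$. On the finitely many groups with $n<n_0$, our argument gives only the exponents in Theorem \ref{t2}, and for the smallest groups it gives none.

\end{document}
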